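\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\,{\rm d}}
\def\div{{\rm div}}

\begin{document}

\title[Fisher-KPP fronts for general initial supports]{Locating Fisher-KPP fronts for general initial supports in periodic media - Two-scale approach with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fisher-KPP equation in $\R^d$ with periodic diffusion, advection and reaction. The support of the initial datum may be unbounded and of any shape, provided it is uniformly thick. We prove that, at time $t$, the invasion front lies at a bounded distance from the set where the solution of the linearized equation equals $t$. The bound is uniform with respect to the support. This law contains the known logarithmic delays as special cases, gives the optimal range of all possible delays, and settles a conjecture of Hamel and Rossi on initial supports bounded by logarithmic graphs. The main tool is a two-scale expansion with drift in which every point of the support has its own moving frame.
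\end{abstract}

\maketitle

\section{Introduction and setting of the problem}

Equations of Fisher-KPP type model the invasion of an unstable state, be it by a population in a patchy habitat or by an autocatalytic reaction in a porous medium. The speed of the invasion can be read off from the linearized equation. Its position is more delicate: saturation holds the front back by a distance which grows with time, and this lag depends on the shape of the region initially occupied. So far the lag has been computed one shape at a time. We give here a single law which covers general shapes.

Consider first the equation $\partial_tu=\Delta u+u(1-u)$, for which the speed is $2$. For a step initial datum the lag behind $2t$ is $\frac32\log t+O(1)$ \cite{Br78,Br83}. For compactly supported data in $\R^d$ it is $\frac{d+2}{2}\log t+O(1)$ \cite{Ga,Du,RRR}. Two-dimensional data trapped between two steps are studied in \cite{RR}. The result of \cite{Ma} on branching Brownian motion amounts to a lag $\frac{4-d}{2}\log t+O(1)$ at the center of an initially empty ball. In periodic media, the speed is given in \cite{FG}, and the lag in \cite{HNRR,LTZ} for $d=1$ and in \cite{Sh} for compactly supported data in any dimension (see \cite{HW} for periodic lattices).

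General unbounded supports $U$ were investigated by Hamel and Rossi \cite{HR1,HR2}. In a homogeneous medium, they located the front at distance $2t+o(t)$ from $U$. For a subgraph $U=\{x_d\le\gamma(x')\}$ such that $\gamma(x')/\log|x'|\to\kappa\ge1-d$, they proved that the lag is at least
\begin{equation}\label{eq:conj}
\frac{3-\kappa}{2}\,\log t+o(\log t),
\end{equation}
and conjectured that it is equal to this quantity. To our knowledge, no result locates the front of a general support up to a bounded error, even in a homogeneous medium.

Our model is the following. Let $d\ge1$ and $Y=[0,1]^d$. We are given a symmetric, uniformly coercive matrix $A(x)$, a velocity field $b(x)$ and a growth rate $r(x)>0$, all smooth and $Y$-periodic. No condition is imposed on the divergence or the mean of $b$. We consider
\begin{equation}\label{eq:kpp}
\partial_tu+b\cdot\nabla u-\div(A\nabla u)=f(x,u)\ \text{ in }(0,\infty)\times\R^d,\qquad u(0,\cdot)=u_0 .
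\end{equation}
The reaction term is Lipschitz on $\R^d\times[0,1]$, is $Y$-periodic in $x$, vanishes for $u=0$ and $u=1$, and satisfies
\begin{equation}\label{eq:f}
f(x,s)>0,\qquad 0\le r(x)s-f(x,s)\le C_f\,s^{1+\alpha}\qquad\text{for }0<s<1,
\end{equation}
with $\alpha\in(0,1]$. The initial datum is measurable, $0\le u_0\le1$, and $U=\{u_0>0\}$ is not empty. Our only further assumption is that, for some $R_0,c_0>0$,
\begin{equation}\label{eq:thick}
\int_{B(y,R_0)}u_0(y')\dd y'\ge c_0\qquad\text{for every }y\in U .
\end{equation}
This thickness condition holds for every nontrivial compactly supported datum. It also holds for the indicator function of any union of unit balls, of any Lipschitz subgraph, and of the complement of any convex set.

Let $V$ be the solution of the linearized problem
\begin{equation}\label{eq:lin}
\partial_tV+b\cdot\nabla V-\div(A\nabla V)=r(x)V,\qquad V(0,\cdot)=u_0 .
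\end{equation}
Our main result (Theorem \ref{thm:main}) states that, for every level $\ell\in(0,1)$ and all $t\ge1$,
$$
\{x: V(t,x)\ge C_\ell\,t\}\subset\{x:u(t,x)\ge\ell\}\subset\{x: V(t,x)\ge t/C_\ell\},
$$
and that, for large times, these sets are at a bounded Hausdorff distance from each other. The constant $C_\ell$ depends on $u_0$ only through $R_0$ and $c_0$. The whole effect of the nonlinearity on the position of the front is thus one factor $t$, whatever the dimension, the medium and the support. In explicit terms, the front is located where
\begin{equation}\label{eq:explicit}
\int_{\R^d}u_0(y)\exp\Big(-t\,I\Big(\frac{x-y}{t}\Big)\Big)\dd y\ \asymp\ t^{\frac{d+2}{2}},
\end{equation}
the function $I$ being computed from a cell problem. Every lag is then obtained by Laplace's method. In particular we prove the conjecture \eqref{eq:conj} for all nonlinearities satisfying \eqref{eq:f}.

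The method comes from homogenization. Allaire and Hutridurga \cite{AH}, building on \cite{MP}, upscale a nonlinear model with strong convection by working in a frame which moves with the effective drift, with a cell problem and a dispersion tensor that depend on the macroscopic state. We use this idea with the velocity $\xi=(x-y)/t$ as the macroscopic state, where $y$ is a point of $U$. For each $\xi$ there is a cell problem whose effective drift is exactly $\xi$. In the variables $(1/t,\xi)$ the homogenized equation is a pure diffusion equation, for which barriers are easy to write. Different points $y$ have different drifts, so we build one barrier for each $y$ and integrate over $U$.

Several other ingredients are classical. The comparison with linear problems in moving domains goes back to \cite{Ga,HNRR}, and correctors are inserted in barriers as in \cite{Ev}. Our two bounds are analytic counterparts of the truncated first and second moment methods of \cite{Br78}. The new point is the choice of the barriers, which adapts them to the unknown distribution of the points $y$ that matter.

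The plan is as follows. Section \ref{sec:cell} introduces the cell problems and the two-scale expansion (Proposition \ref{prop:exp}), and deduces bounds on the fundamental solution. Section \ref{sec:bar} identifies the relevant part of the support and constructs the barriers (Lemma \ref{lem:bar}). Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Section \ref{sec:lag} computes the resulting lags.

\section{Cell problems and two-scale expansion with drift}\label{sec:cell}

This section deals with the linear operators
$$
L=\div(A\nabla\,\cdot)-b\cdot\nabla+r,\qquad \cP=\partial_t-L .
$$
Throughout, $c$ and $C$ are positive constants depending only on $d,A,b,r,f,R_0,c_0$, and $g\asymp h$ means $ch\le g\le Ch$. Repeated indices are summed. Differential inequalities for continuous functions are meant in the sense of distributions. By \eqref{eq:f} and the maximum principle,
\begin{equation}\label{eq:basic}
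-C_fu^{1+\alpha}\le\cP u\le0,\qquad e^{-C_ft}V\le u\le V\le e^{Ct},\qquad u\le 1 .
\end{equation}

For $\lambda\in\R^d$, let $L_\lambda=e^{\lambda\cdot x}Le^{-\lambda\cdot x}$ act on periodic functions. By the Krein-Rutman theorem it has a simple principal eigenvalue $k(\lambda)$, with positive direct and adjoint eigenfunctions $\varphi$ and $\varphi^*$. We put $\rho=\varphi\varphi^*$ and normalize by $\int_Y\varphi=\int_Y\rho=1$. These objects are smooth in $\lambda$. The function $E_\lambda=e^{-\lambda\cdot x+k(\lambda)t}\varphi$ satisfies $\cP E_\lambda=0$, and $\cP(E_\lambda w)=0$ if and only if
\begin{equation}\label{eq:w}
\rho\,\partial_tw+B\cdot\nabla w-\div(\rho A\nabla w)=0,
\qquad B=\rho\Big(b+2A\lambda-2A\frac{\nabla\varphi}{\varphi}\Big)+A\nabla\rho .
\end{equation}
The equation for $\varphi^*$ says that $\div B=0$. Hence \eqref{eq:w} is a convection-diffusion equation of the kind homogenized in \cite{AH}. The next lemma, which is well known (compare \cite{HNRR,Sh}), identifies its effective coefficients.

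\begin{lem}\label{lem:cell}
The periodic functions $\chi_i=-\varphi^{-1}\partial_{\lambda_i}\varphi$ solve the cell problem
\begin{equation}\label{eq:cell}
B\cdot(e_i+\nabla\chi_i)-\div\big(\rho A(e_i+\nabla\chi_i)\big)=\rho\,\partial_ik(\lambda)\quad\text{in }Y .
\end{equation}
The effective drift and the dispersion tensor are
$$
b^*:=\int_YB=\nabla k,\qquad
A^*_{ij}:=\int_Y\rho A(e_i+\nabla\chi_i)\cdot(e_j+\nabla\chi_j)=\frac12\,\partial_{ij}k .
$$
Moreover $A^*$ is positive definite, $k(0)>0$ and $k(\lambda)\ge c|\lambda|^2-C$.
\end{lem}

\begin{proof}
Let $h_i=x_i-t\,\partial_ik+\chi_i$. Differentiating $E_\lambda$ once and twice in $\lambda$ shows that $h_i$ and $h_ih_j+t\,\partial_{ij}k-\partial_{\lambda_j}\chi_i$ solve \eqref{eq:w}. The first fact is \eqref{eq:cell}, whose average gives $b^*$. The second one gives
$$
2\rho A\nabla h_i\cdot\nabla h_j=\rho\,\partial_{ij}k-B\cdot\nabla\partial_{\lambda_j}\chi_i+\div(\rho A\nabla\partial_{\lambda_j}\chi_i),
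$$
whose average gives $A^*$. This matrix is definite since $e+\nabla(e\cdot\chi)$ has mean $e$. Clearly $k(0)\ge\min r>0$. Finally, $\psi=\lambda\cdot x-\log\varphi$ satisfies $k=-\div(A\nabla\psi)+A\nabla\psi\cdot\nabla\psi+b\cdot\nabla\psi+r$. We average over $Y$ and use $\int_Y\nabla\psi=\lambda$.
\end{proof}

It follows that $\nabla k$ is a diffeomorphism of $\R^d$. The Legendre transform
$$
I(\xi)=\sup_{\lambda\in\R^d}\big(\lambda\cdot\xi-k(\lambda)\big)
$$
is smooth, strictly convex and superlinear, and $\min I=-k(0)$. Therefore
\begin{equation}\label{eq:gradI}
|\nabla I|\ge c\quad\text{on }\{I\ge-k(0)/2\}.
\end{equation}
From now on, $\varphi$ and $A^*$ are evaluated at $\lambda=\nabla I(\xi)$, which is the value for which $b^*=\xi$. We write $M=\nabla^2I=(2A^*)^{-1}$. For a point $y\in\R^d$ we define
$$
\sigma=\frac1t,\qquad \xi=\frac{x-y}{t},\qquad S_y(t,x)=t\,I(\xi),\qquad \Gamma_y(t,x)=t^{-d/2}e^{-S_y(t,x)} .
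$$

Let $F(\sigma,\xi)$ be smooth. We denote by $F_i,F_{ij}$ its derivatives in $\xi$, and by $\varphi_i,\varphi_{ij}$ the derivatives of $\varphi$ in $\lambda$. The two-scale function associated with $F$ is
$$
\cT_yF=\Gamma_y\,\varphi\,\widehat F,\qquad
\varphi\widehat F=F\varphi-\sigma\Big(F_i\varphi_i+\frac12FM_{ij}\varphi_{ij}\Big)+\frac{\sigma^2}{2}F_{ij}\varphi_{ij},
$$
where the periodic functions are evaluated at $x$. We define $\cA F$ by
$$
\cP(\cT_yF)=\sigma^2\,\Gamma_y\,\varphi\,\cA F ,
$$
and we put $[F]_j=\sum_{2i+|l|=j}|\partial_\sigma^i\partial_\xi^lF|$, a pointwise quantity.

\begin{prop}\label{prop:exp}
For $\sigma\le1$ and $|\xi|\le R$, uniformly in $y$,
\begin{align}
|\widehat F-F|&\le C_R\big(\sigma[F]_0+\sigma[F]_1+\sigma^2[F]_2\big),\label{eq:corr}\\
|\cA F+\partial_\sigma F+A^*:\nabla^2_\xi F|&\le C_R\big([F]_0+[F]_1+\sigma[F]_2+\sigma[F]_3+\sigma^2[F]_4\big).\label{eq:hom}
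\end{align}
\end{prop}

\begin{proof}
Estimate \eqref{eq:corr} is immediate. Let $z$ denote the cell variable and let $\cK=L_\lambda-k(\lambda)$ act on $z$. Its derivatives in $\lambda$ are
$$
\cK_i=-\big(2A(\nabla_z-\lambda)+\div A-b\big)_i-\xi_i,\qquad \cK_{ij}=2A_{ij}-2A^*_{ij}.
$$
Differentiating $\cK\varphi=0$ gives
\begin{equation}\label{eq:id}
\cK\varphi_i+\cK_i\varphi=0,\qquad \cK\varphi_{ij}+\cK_i\varphi_j+\cK_j\varphi_i+\cK_{ij}\varphi=0 .
\end{equation}
We have $\nabla S_y=\lambda$, $\partial_tS_y=-k(\lambda)$, $\nabla^2S_y=\sigma M$ and $M_{ij}A^*_{ij}=d/2$. For a function $\Phi(\sigma,\xi,z)$ evaluated at $z=x$, the chain rule therefore yields
$$
\Gamma_y^{-1}\cP(\Gamma_y\Phi)=-\cK\Phi+\sigma\Big(\frac12M_{ij}\cK_{ij}\Phi+\cK_i\partial_{\xi_i}\Phi\Big)-\sigma^2\big(\partial_\sigma\Phi+A:\nabla_\xi^2\Phi\big).
$$
We take $\Phi=\varphi\widehat F$ and recall that $\partial_{\xi_i}\varphi=M_{ij}\varphi_j$. The term of order $\sigma^0$ vanishes. The coefficient of $\sigma$ is
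$$
F_i(\cK\varphi_i+\cK_i\varphi)+\frac12FM_{ij}\big(\cK\varphi_{ij}+2\cK_i\varphi_j+\cK_{ij}\varphi\big),
$$
which vanishes by \eqref{eq:id}. Up to terms bounded by $C_R([F]_0+[F]_1)$, the coefficient of $\sigma^2$ is
$$
-\frac12F_{ij}\big(\cK\varphi_{ij}+2\cK_i\varphi_j+\cK_{ij}\varphi\big)-\varphi\big(\partial_\sigma F+A^*:\nabla^2_\xi F\big),
$$
and the first bracket again gives no contribution. The coefficients of $\sigma^3$ and $\sigma^4$ involve derivatives of $F$ of parabolic order at most $3$ and $4$ respectively. This proves \eqref{eq:hom}.
\end{proof}

Let $p(t,x,y)$ be the fundamental solution of $\cP$, so that $V(t,x)=\int p(t,x,y)u_0(y)\dd y$. Bounds of the following type are known \cite{No,HKN}. We include the short proof.

\begin{prop}\label{prop:ker}
For every $R>0$,
\begin{equation}\label{eq:ker}
C_R^{-1}\Gamma_y(t,x)\le p(t,x,y)\le C_R\Gamma_y(t,x)\qquad\text{if }t\ge1,\ |x-y|\le Rt .
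\end{equation}
There exists $R_1$ such that
\begin{equation}\label{eq:tail}
\int_{|x-y|\ge R_1t}\big(p(t,x,y)+\Gamma_y(t,x)\big)\dd y\le Ce^{-t}\qquad\text{for }t\ge1 .
\end{equation}
\end{prop}

\begin{proof}
Since $\div B=0$, equation \eqref{eq:w} and its adjoint are contractions in $L^1(\rho\dd x)$ and satisfy $\frac{\rm d}{{\rm d}t}\int\rho w^2=-2\int\rho A\nabla w\cdot\nabla w$. Nash's argument \cite{Na} then gives $\|w(t)\|_{L^\infty}\le Ct^{-d/2}\|w(0)\|_{L^1}$. In other words,
$$
p(t,x,y)\le C\,t^{-d/2}e^{-\lambda\cdot(x-y)+k(\lambda)t},
$$
locally uniformly in $\lambda$. By definition of $I$, the same bound holds for $\Gamma_y$. The choice $\lambda=\nabla I(\xi)$ gives the upper bound in \eqref{eq:ker}, and the choice $\lambda=\xi/|\xi|$ gives \eqref{eq:tail}.

For the lower bound, take $F=(R+1)^2-|\xi|^2+\Lambda\sigma$ on $\{|\xi|\le R+2\}$. By \eqref{eq:hom}, $\cA F\le-\Lambda+C_R(1+\Lambda\sigma)$. We fix $\Lambda$ large and then $T$ large. For $t\ge T$ we then have $\cA F\le0$, together with $\widehat F<0$ on $\{|\xi|=R+2\}$ and $\widehat F\ge1/2$ on $\{|\xi|\le R\}$. By positivity and periodicity, $p$ is bounded below on $\{1\le t\le T,\ |\xi|\le R+2\}$, uniformly in $y$. The maximum principle shows that $p$ lies above a fixed positive multiple of $\cT_yF$ for $t\ge T$, and the result follows.
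\end{proof}

\section{A priori estimates and barriers}\label{sec:bar}

We measure the position of a point with respect to the expected front by
$$
\zeta(t,x)=\log\frac{t}{V(t,x)} .
$$
The solution will be estimated at one point $(t_0,x_0)$ at a time, with barriers which depend on that point. We write
$$
\sigma_0=\frac1{t_0},\quad V_0=V(t_0,x_0),\quad\zeta_0=\zeta(t_0,x_0),\quad \xi_0=\frac{x_0-y}{t_0},\quad S_y^0=S_y(t_0,x_0),
$$
and we introduce the probability measure $\pi(\mathrm{d}y)=V_0^{-1}p(t_0,x_0,y)u_0(y)\dd y$. We also set $N=d+2$ and $\delta_0=\min(1/2,k(0)/8)$. The following lemma is the only place where thickness is used.

\begin{lem}\label{lem:src}
For $y\in U$, $t\ge1$ and $|x-y|\le Rt$,
\begin{equation}\label{eq:own}
S_y(t,x)\ge\zeta(t,x)-\frac{d+2}{2}\log t-C_R .
\end{equation}
Assume that $t_0$ is large and $|\zeta_0|\le\delta_0t_0$. Then the set
$$
U_0=\big\{y\in U:\ |x_0-y|\le R_1t_0,\ \ S^0_y\le\zeta_0+N\log t_0\big\}
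$$
satisfies $\pi(U_0)\ge1-1/t_0$, and
\begin{equation}\label{eq:U0}
|S_y^0-\zeta_0|\le N\log t_0,\qquad |I(\xi_0)|\le k(0)/4\qquad\text{for }y\in U_0 .
\end{equation}
\end{lem}

\begin{proof}
For $y'\in B(y,R_0)$ we have $|S_{y'}-S_y|\le C_R$. Thus \eqref{eq:thick} and \eqref{eq:ker} give $V\ge C_R^{-1}\Gamma_y$, which is \eqref{eq:own}. Both bounds in \eqref{eq:U0} follow. By Proposition \ref{prop:ker},
$$
V_0\,\pi(U\setminus U_0)\le Ct_0^{d/2-N}e^{-\zeta_0}+Ce^{-t_0}\le e^{-\zeta_0}=V_0/t_0 .\qedhere
$$
\end{proof}

Fix $y\in U_0$, a small number $\eta>0$ and a parameter $a\ge1/\eta$. For $\sigma\ge\sigma_0$, that is for $t\le t_0$, we define
\begin{gather*}
\tau=\sigma-\sigma_0,\qquad \varrho=\big(\tau+|\xi-\xi_0|^2+a^2\sigma_0^2\big)^{1/2},\\
q=I(\xi)-I(\xi_0)+a\sigma_0,\qquad \beta=\varrho^{3/2}+\sigma_0^{1/2}\varrho^{1/2}.
\end{gather*}
Here $\varrho$ is a regularized parabolic distance to $(\sigma_0,\xi_0)$ and $q$ is a coordinate normal to the front. The function $\beta$ bends the boundary $\{q=0\}$. Its first term matters for $t\le t_0/2$ and its second term for $t$ close to $t_0$. The errors will be absorbed by the concave function
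$$
\Psi(m)=\sigma_0^{1/4}m^{3/4}-m^{5/4},\qquad \omega=-\Psi''(m)\asymp\sigma_0^{1/4}m^{-5/4}+m^{-3/4}.
$$
In the rest of this section the constants do not depend on $\eta$, $a$ or $y$.

\begin{lem}\label{lem:bar}
Let $m$ be either $q$ or $q+\beta$. If $\eta$ is small enough, the following holds at every point where $\varrho\le\eta$ and $m\ge\beta/2$:
\begin{gather}
\sigma\le\eta^{1/2}\beta,\quad \beta\le2\eta^{1/2}\varrho,\quad m\le C\varrho,\quad |\Psi(m)|\le C\eta^{1/8}m,\quad \omega m^2\ge c\sigma,\label{eq:b1}\\
|\widehat F-F|\le C\sigma\quad\text{for }F=q,\ \beta,\ \Psi(m),\label{eq:b2}\\
\cA\Psi(m)\ge c\,\omega,\qquad|\cA q|+|\cA\beta|\le C\eta^{1/4}\omega .\label{eq:b3}
\end{gather}
\end{lem}

\begin{proof}
We have $\sigma_0\le\eta\varrho$, $\tau\le\varrho^2$, $\varrho\le\eta$ and $|q|\le C\varrho$. The first three inequalities in \eqref{eq:b1} follow. They imply
$$
\omega m\asymp(\sigma_0/m)^{1/4}+m^{1/4}\le C\eta^{1/8},
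$$
and hence the fourth one. The last one follows from $m\ge\beta/2$, $\beta\ge\sigma_0$ and $\beta^{5/4}\ge\tau^{15/16}\ge\tau$.

For $0\le j\le4$ we have $[\beta]_j\le C\beta\varrho^{-j}$ by homogeneity, $[q]_j\le C$, and $|\Psi^{(j)}(m)|\le C\omega m^{2-j}$. Consequently $[m]_j\le Cm^{1-j}$, and the chain rule gives
$$
[\Psi(m)]_j\le C\omega m^{2-j}.
$$
Since $\sigma\le2\eta^{1/2}m$, \eqref{eq:b2} follows from \eqref{eq:corr}. Next, using $m\le C\varrho$,
\begin{equation}\label{eq:small}
1+\beta\varrho^{-2}=1+\varrho^{-1/2}+\sigma_0^{1/2}\varrho^{-3/2}\le C\eta^{1/4}\big(\varrho^{-3/4}+\sigma_0^{1/4}\varrho^{-5/4}\big)\le C\eta^{1/4}\omega .
\end{equation}
By \eqref{eq:hom}, $|\cA q|\le C$ and $|\cA\beta|\le C\beta\varrho^{-2}$, which proves the second part of \eqref{eq:b3}. Finally,
$$
-\partial_\sigma\Psi(m)-A^*:\nabla_\xi^2\Psi(m)=\omega\,A^*\nabla_\xi m\cdot\nabla_\xi m-\Psi'(m)\big(\partial_\sigma m+A^*:\nabla^2_\xi m\big).
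$$
We have $|\nabla_\xi m|\ge c$ by \eqref{eq:gradI}, \eqref{eq:U0} and $|\nabla_\xi\beta|\le C\eta^{1/2}$. The last term is $O(\eta^{1/4}\omega)$ by \eqref{eq:small}. For $F=\Psi(m)$, the right hand side of \eqref{eq:hom} is at most $C\omega(m+\sigma/m)\le C\eta^{1/2}\omega$. Hence $\cA\Psi(m)\ge c\omega$ for small $\eta$.
\end{proof}

We also need these quantities in the original variables. By definition,
\begin{equation}\label{eq:tq}
tq=S_y(t,x)-\frac{t}{t_0}\,(S^0_y-a).
\end{equation}

\begin{lem}\label{lem:var}
Let $\varrho\le\eta$, with $\eta$ small, and put $\theta=t_0-t$ and $\bar\varrho=\varrho/\sigma_0$. If $t\le t_0/2$, then
\begin{equation}\label{eq:early}
t\ge\frac1{2\eta^2},\qquad t\beta\ge\frac12t^{1/4},\qquad \frac{t}{t_0}\log t_0\le\log t .
\end{equation}
If $t_0/2\le t\le t_0$, then
\begin{equation}\label{eq:late}
\bar\varrho\ge\frac1\eta,\qquad t\beta\ge\frac12\bar\varrho^{\,1/2},\qquad\theta+|x-x_0|\le C\bar\varrho^{\,2},\qquad\frac{\theta}{t_0}\log t_0\le2\log\bar\varrho .
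\end{equation}
\end{lem}

\begin{proof}
In the first case, $\sigma/2\le\tau\le\eta^2$ and $\beta\ge\tau^{3/4}$. In the second case, $\bar\varrho\ge a$, $\beta\ge\sigma_0\bar\varrho^{\,1/2}$, $\theta=\tau tt_0\le\bar\varrho^{\,2}$ and $|x-x_0|\le t|\xi-\xi_0|+\theta|\xi_0|$. The two logarithmic bounds hold because $s^{-1}\log s$ decreases for $s\ge e$; the second one is trivial if $\bar\varrho^{\,2}\ge t_0$.
\end{proof}

\section{Location of the front}\label{sec:main}

We can now state and prove the main result.

\begin{thm}\label{thm:main}
Assume \eqref{eq:f} and \eqref{eq:thick}. Let $u$ and $V$ solve \eqref{eq:kpp} and \eqref{eq:lin}, and let $\zeta=\log(t/V)$. There exist $C,\delta>0$ such that, for all $t\ge1$ and $x\in\R^d$,
\begin{align}
u&\le C(1+\zeta)e^{-\zeta}&&\text{if }\zeta\ge0,\label{eq:up}\\
u&\ge C^{-1}(1+\zeta)e^{-\zeta}&&\text{if }0\le\zeta\le\delta t.\label{eq:low}
\end{align}
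For every $\ell\in(0,1)$ there exists $C_\ell$ such that, for $t\ge1$,
\begin{equation}\label{eq:sets}
\{V(t,\cdot)\ge C_\ell\,t\}\subset\{u(t,\cdot)\ge\ell\}\subset\{V(t,\cdot)\ge t/C_\ell\}.
\end{equation}
For $t\ge C_\ell$, the Hausdorff distance between $\{u(t,\cdot)\ge\ell\}$ and $\{V(t,\cdot)\ge t\}$ is at most $C_\ell$. All constants depend on $u_0$ only through $R_0$ and $c_0$.
\end{thm}

The proof rests on two propositions. In each of them, the constants are independent of $\eta$ until $\eta$ is fixed.

\begin{prop}\label{prop:up}
If $t_0$ is large and $0\le\zeta_0\le\delta_0t_0$, then $u(t_0,x_0)\le C(1+\zeta_0)e^{-\zeta_0}$.
\end{prop}

\begin{proof}
We construct a supersolution of the linear equation in
$$
D=\{(t,x):\ 1\le t\le t_0,\ V(t,x)<2t\}.
$$

\emph{Step 1: choice of $a$.} For $j\ge0$, tile $\R^d$ by cubes of side $2^{-j}t_0$. Let $Q_j(y)$ be the intersection of $U_0$ with the cube containing $y$, and set
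$$
J(y)=\sum_{j\ge0}\frac{2^{-j(d+1)}}{\pi(Q_j(y))}\ge1 .
$$
At most $C2^{jd}$ cubes of the $j$-th tiling meet $U_0$. Therefore
\begin{equation}\label{eq:J}
\int_{U_0}J\dd\pi\le C .
\end{equation}
For $y\in U_0$ with $J(y)<\infty$, we take $a=a(y)=\eta^{-1}+2\zeta_0+2\log J(y)$.

\emph{Step 2: if $\eta$ is small, then $q\ge-\beta/2$ in $D\cap\{\varrho\le\eta\}$.} Suppose first that $t\le t_0/2$. In $D$ we have $\zeta\ge-\log2$, so $S_y\ge-C\log t$ by \eqref{eq:own}. Also $S^0_y-a\le N\log t_0$ by \eqref{eq:U0}. Then \eqref{eq:tq} and \eqref{eq:early} give $tq\ge-C\log t\ge-t\beta/2$.

Suppose now that $t\ge t_0/2$. Choose $j$ with $2^{j-1}\le\bar\varrho^{\,2}<2^j$, and let $y'\in Q_j(y)$. The function $(t,X)\mapsto tI(X/t)$ has second derivatives $O(1/t_0)$ on the convex set $\{t_0/2\le t\le t_0,\ |X|\le Ct_0\}$. Hence, by \eqref{eq:late},
$$
\big|\big(S_{y'}(t,x)-S^0_{y'}\big)-\big(S_y(t,x)-S^0_y\big)\big|\le C\,\frac{|y-y'|\,(\theta+|x-x_0|)}{t_0}\le C .
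$$
We keep only the contribution of $Q_j(y)$ to $V(t,x)$ and use \eqref{eq:ker}:
$$
2t_0>V(t,x)\ge c\,V_0\,\pi(Q_j(y))\,e^{-(S_y-S^0_y)}\ge c\,t_0\,e^{-\zeta_0}J(y)^{-1}\bar\varrho^{\,-2d-2}e^{-(S_y-S_y^0)} .
$$
Thus $S_y-S^0_y\ge-\zeta_0-\log J(y)-C\log\bar\varrho$. Since $S^0_y\ge-N\log t_0$, we deduce from \eqref{eq:tq}, \eqref{eq:late} and the choice of $a$ that
$$
tq=(S_y-S^0_y)+\frac{\theta}{t_0}S^0_y+\frac{t}{t_0}a\ge-C\log\bar\varrho\ge-t\beta/2 .
$$

\emph{Step 3: the supersolution.} Let $m=q+\beta$ and $F=m+\Psi(m)$. By Step 2, Lemma \ref{lem:bar} applies in $D\cap\{\varrho\le\eta\}$. We fix $\eta$ so small that, on this set,
$$
\cA F\ge0,\qquad \sigma\le\beta/4\le m/2\le\widehat F\le2m .
$$
In particular $\widehat F\ge\eta^{3/2}/4$ where $\varrho=\eta$. By \eqref{eq:ker} there is a constant $K$ such that $K\cT_yF\ge\sigma p$ in $D\cap\{\varrho\le\eta\}$ and $K\cT_yF\ge2p$ on $D\cap\{\varrho=\eta\}$. We define in $D$
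$$
\overline w_y=\min(p,K\cT_yF)\ \text{ if }\varrho\le\eta,\qquad \overline w_y=p\ \text{ otherwise},
$$
where $p=p(t,x,y)$. For the remaining points $y\in U$ we put $\overline w_y=p$. Each $\overline w_y$ is continuous in $D$, equals $p$ at $t=1$, and satisfies $\cP\overline w_y\ge0$ and $p/t\le\overline w_y\le p$. Hence $\overline u=\int\overline w_y\,u_0(y)\dd y$ is continuous and
$$
\cP\overline u\ge0,\qquad \overline u\ge V/t\quad\text{in }D,\qquad \overline u=V\ge u\quad\text{at }t=1 .
$$
The function $(u-\overline u)^+$ vanishes wherever $V\ge t$, because $u\le1$. Extended by zero outside $D$, it is a bounded continuous subsolution for $\cP$ in $[1,t_0]\times\R^d$ with zero initial value. So $u\le\overline u$ in $D$.

At the point $(t_0,x_0)$ we have $\varrho=q=a\sigma_0$. Whether or not $a\sigma_0\le\eta$, this gives $\overline w_y(t_0,x_0)\le Ca\sigma_0\,p(t_0,x_0,y)$. By Lemma \ref{lem:src} and \eqref{eq:J},
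$$
u(t_0,x_0)\le C\frac{V_0}{t_0}\int_{U_0}a\dd\pi+V_0\,\pi(U\setminus U_0)\le C(1+\zeta_0)e^{-\zeta_0}.\qedhere
$$
\end{proof}

\begin{prop}\label{prop:low}
There exist $a_0,\delta>0$ such that, if $t_0$ is large and $a_0\le\zeta_0\le\delta t_0$, then $u(t_0,x_0)\ge c\,\zeta_0e^{-\zeta_0}$.
\end{prop}

\begin{proof}
We take $a_0=1/\eta$, $\delta=\min(\delta_0,\eta/2)$, and $a=\zeta_0$ for all $y\in U_0$. We work in a strip $T\le t\le t_0$, where $T$ depends only on $\eta$.

\emph{Step 1: a subsolution for each $y$.} On the set $O=\{\varrho\le\eta,\ q\ge\beta/2\}$ we apply Lemma \ref{lem:bar} with $m=q$, and we define
$$
F=q-\Psi(q)-2\beta+G,\qquad G=-\Lambda|\xi-\xi_0|^2+\Lambda'\tau .
$$
Let $C_1$ be such that $\frac32q\le C_1\varrho$, and take $\Lambda=4C_1/\eta$. By \eqref{eq:hom}, $\cA G\le-\Lambda'+C\Lambda+C\Lambda'\sigma$. We take $\Lambda'=2C\Lambda$ and then $T$ so large that, for $t\ge T$,
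$$
\cA G\le0,\qquad\Lambda'\tau\le\tau^{3/4}/4\le\beta/4,\qquad\Lambda\sigma\le1,\qquad\tau\le\eta^2/4 .
$$
Since $\Lambda\eta\le C$, \eqref{eq:corr} gives $|\widehat G-G|\le C\sigma$ with $C$ independent of $\eta$. By Lemma \ref{lem:bar} we can therefore fix $\eta$ so small that
\begin{equation}\label{eq:F}
\cA F\le-c\,\omega,\qquad\widehat F\le\frac32(q-\beta)-\Lambda|\xi-\xi_0|^2\qquad\text{in }O,
\end{equation}
and such that $\widehat F\ge q/2=\zeta_0\sigma_0/2$ at $(t_0,x_0)$. Note that this point belongs to $O$, since there $q=\varrho=\zeta_0\sigma_0\le\eta/2$.

By \eqref{eq:F}, $\widehat F<0$ where $q<\beta$. It is also negative where $\varrho=\eta$, because there $|\xi-\xi_0|^2\ge\eta^2/2$. Hence the function $\underline w_y$, equal to $(\cT_yF)^+$ in $O$ and to zero elsewhere, is Lipschitz. Put $n=tq$. Kato's inequality, \eqref{eq:F} and the bound $\omega q^2\ge c\sigma$ give
\begin{equation}\label{eq:sub}
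\cP\underline w_y\le-c\,\sigma\Gamma_y\,n^{-2}\,\mathbf 1_{\{\underline w_y>0\}},\qquad\underline w_y\le C\sigma\Gamma_y\,n\,\mathbf 1_{\{\underline w_y>0\}} .
\end{equation}
Moreover $n\ge t\beta\ge1$ wherever $\underline w_y>0$.

\emph{Step 2: a moment bound.} For fixed $(t,x)$, consider the measure
$$
\nu(\mathrm{d}y)=\sigma\Gamma_y(t,x)\,\mathbf 1_{\{\underline w_y(t,x)>0\}}\,u_0(y)\dd y\qquad\text{on }U_0 .
$$
Let $l=(3+\alpha)/\alpha$. We claim that
\begin{equation}\label{eq:mom}
\int n^l\dd\nu\le C .
\end{equation}
By \eqref{eq:tq}, $S_y=n+\frac{t}{t_0}(S^0_y-\zeta_0)$, and $|S^0_y-\zeta_0|\le N\log t_0$.

If $t\le t_0/2$, then \eqref{eq:early} gives $S_y\ge n-N\log t$ and $n\ge t^{1/4}/2$. So $\sigma\Gamma_yn^l\le t^Nn^le^{-n}\le Ct^{-d}$. Since $\nu$ is carried by $\{|x-y|\le Ct\}$, the claim follows in this case.

If $t\ge t_0/2$, then \eqref{eq:late} gives $S_y\ge n+S^0_y-\zeta_0-2N\log\bar\varrho$ and $\bar\varrho\le4n^2$. So
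$$
\sigma\Gamma_y\,n^l\le C\sigma_0e^{\zeta_0}\,\Gamma_y(t_0,x_0)\,n^{l+4N}e^{-n}\le C\,\frac{p(t_0,x_0,y)}{V_0},
$$
and $\int n^l\dd\nu\le C\pi(U_0)\le C$.

\emph{Step 3: superposition.} Let $\underline u=\int_{U_0}\underline w_y\,u_0(y)\dd y$, which is bounded and continuous. By \eqref{eq:sub}, H\"older's inequality and \eqref{eq:mom},
$$
\underline u^{1+\alpha}\le C\Big(\int n\dd\nu\Big)^{1+\alpha}\le C\Big(\int n^{-2}\dd\nu\Big)\Big(\int n^l\dd\nu\Big)^\alpha\le C\int n^{-2}\dd\nu .
$$
Using \eqref{eq:sub} again, we obtain $\cP\underline u\le-c\,\underline u^{1+\alpha}$. At time $T$, \eqref{eq:ker} and \eqref{eq:basic} give $\underline u\le CV\le Cu$. Hence, for a small constant $\varepsilon>0$,
$$
\cP(\varepsilon\underline u)\le-C_f(\varepsilon\underline u)^{1+\alpha},\qquad\varepsilon\underline u(T,\cdot)\le u(T,\cdot).
$$
In view of \eqref{eq:basic}, the comparison principle yields $\varepsilon\underline u\le u$. Finally,
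$$
\underline u(t_0,x_0)\ge c\,\zeta_0\sigma_0V_0\,\pi(U_0)\ge c\,\zeta_0e^{-\zeta_0}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $T_0\ge a_0/\delta$ such that both propositions apply for $t_0\ge T_0$. For $1\le t\le T_0$, \eqref{eq:basic} gives $u\asymp e^{-\zeta}$, hence \eqref{eq:up} and \eqref{eq:low}. If $\zeta\ge\delta_0t$, then $u\le V=te^{-\zeta}\le\delta_0^{-1}\zeta e^{-\zeta}$. With Proposition \ref{prop:up} this proves \eqref{eq:up}, and the second inclusion in \eqref{eq:sets} follows.

Let $L_0=L-r$, so that $(\partial_t-L_0)u\ge0$. On the parabolic boundary of $\{t>T_0,\ \zeta<a_0\}$ we have $u\ge c$, by Proposition \ref{prop:low} and \eqref{eq:basic}. The maximum principle, and \eqref{eq:basic} for $t\le T_0$, give a constant $c_*>0$ such that
\begin{equation}\label{eq:behind}
u\ge c_*\quad\text{in }\{t\ge1,\ \zeta\le a_0\}.
\end{equation}
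Together with Proposition \ref{prop:low}, this proves \eqref{eq:low}.

For the first inclusion in \eqref{eq:sets}, let $\Omega=\{t>1,\ \zeta<0\}$. Proposition \ref{prop:ker} gives $V(t+1,x)\le CV(t,x)+C$, which is at most $CV(t,x)$ in $\Omega$. The interior gradient estimate and the parabolic Harnack inequality give $|\nabla V(t,x)|\le CV(t+1,x)$. Thus $|\nabla\zeta|\le C$ in $\Omega$, and for $0<\mu\le1$,
$$
(\partial_t-L_0)e^{\mu\zeta}=\mu e^{\mu\zeta}\big(t^{-1}-r-(1+\mu)A\nabla\zeta\cdot\nabla\zeta\big)\ge-C\mu e^{\mu\zeta}\quad\text{in }\Omega .
$$
Fix $\ell'\in(\ell,1)$. There is $c_\ell>0$ such that $f(x,s)\ge c_\ell$ for $c_*\le s\le\ell'$. By \eqref{eq:behind},
$$
(\partial_t-L_0+c_\ell)(\ell'-u)^+\le0\quad\text{in }\Omega .
$$
We choose $\mu$ with $C\mu\le c_\ell$. On the parabolic boundary of $\Omega$ we have $e^{\mu\zeta}\ge c$, since $V(1,\cdot)\le C$. The maximum principle gives $\ell'-u\le Ce^{\mu\zeta}$ in $\Omega$. So $u\ge\ell$ as soon as $V/t$ is large enough.

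It remains to estimate the Hausdorff distance. By \eqref{eq:sets} it suffices to show that, given $K\ge1$ and for large $t_0$, every $x_0$ with $t_0/K\le V_0\le Kt_0$ lies within a bounded distance of $\{V(t_0,\cdot)\ge Kt_0\}$. By Lemma \ref{lem:src} and \eqref{eq:gradI}, there is a vector $e\in\{\pm e_1,\dots,\pm e_d\}$ such that the set of $y\in U_0$ with $e\cdot\nabla I(\xi_0)\ge c$ has $\pi$-measure at least $1/(4d)$. For such $y$ and $0\le h\le\sqrt{t_0}$ we have $S_y(t_0,x_0-he)\le S^0_y-ch+C$. By \eqref{eq:ker}, $V(t_0,x_0-he)\ge c\,e^{ch}V_0$. We take $h$ large, depending only on $K$.
\end{proof}

By Proposition \ref{prop:ker}, the relation $V\asymp t$ is equivalent to \eqref{eq:explicit} for large $t$.

\begin{rem}
Some assumption like \eqref{eq:thick} is necessary. For $\partial_tu=\Delta u+u(1-u)$ and $u_0=\min(1,e^{-\lambda x_1})$ with $0<\lambda<1$, the front is at $x_1=(\lambda+1/\lambda)t+O(1)$ \cite{Br83}, where $V\asymp1$. Note also that Theorem \ref{thm:main} locates the front but says nothing on the convergence of its profile, which we do not address.
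\end{rem}

\begin{rem}
Let $f=r(x)u(1-u)$ and let $u_0$ be the indicator function of $U$. By McKean's formula \cite{Mc}, $u(t,x)$ is the probability that a periodic branching diffusion started at $x$ has a particle in $U$ at time $t$, while $V(t,x)$ is the expected number of such particles. Theorem \ref{thm:main} says that a thick set is hit with a probability of order one precisely when this expectation is at least of order $t$.
\end{rem}

\section{Logarithmic lags}\label{sec:lag}

We conclude by evaluating the law of Theorem \ref{thm:main}. The first application gives the range of all possible lags in terms of
$$
S_*(t,x)=\inf_{y\in U}\,t\,I\Big(\frac{x-y}{t}\Big).
$$

\begin{cor}\label{cor:range}
Under the assumptions of Theorem \ref{thm:main}, for every $\ell\in(0,1)$ and all large $t$,
$$
\Big\{S_*\le-\frac{d+2}{2}\log t-C_\ell\Big\}\subset\{u\ge\ell\}\subset\Big\{S_*\le\frac{d-4}{2}\log t+C_\ell\Big\}.
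$$
Neither coefficient can be improved in a statement which is uniform in $u_0$.
\end{cor}

\begin{proof}
The first inclusion follows from \eqref{eq:own} and \eqref{eq:sets}. For $|s|\le C\log t$, the coarea formula and \eqref{eq:gradI} give
\begin{equation}\label{eq:coarea}
\int_{\{S_y(t,x)\ge s\}}p(t,x,y)\dd y\asymp t^{d/2}\int_{\{I\ge s/t\}}e^{-tI(\xi)}\dd\xi\asymp t^{d/2-1}e^{-s}.
\end{equation}
So $S_*\ge s$ implies $V/t\le Ct^{(d-4)/2}e^{-s}$, and the second inclusion follows from \eqref{eq:sets}.

If $u_0$ is compactly supported, then $V\asymp t^{-d/2}e^{-S_*}$ for $|x|\le Ct$, so the first coefficient is attained. For the second one, fix $(t,x)$ and let $u_0$ be the indicator function of $\{y:S_y(t,x)\ge s\}$, with $s=\frac{d-4}{2}\log t-C'$. This set is the complement of a convex set, so \eqref{eq:thick} holds with universal constants. By \eqref{eq:coarea} and \eqref{eq:sets}, $u(t,x)\ge\ell$ if $C'$ is large, while $S_*(t,x)=s$.
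\end{proof}

From now on $A={\rm Id}$, $b=0$, $r=1$ and $f=f(u)$. Then $I(\xi)=|\xi|^2/4-1$, and Corollary \ref{cor:range} reads
$$
U+B\Big(0,\,2t-\frac{d+2}{2}\log t-C_\ell\Big)\subset\{u(t,\cdot)\ge\ell\}\subset U+B\Big(0,\,2t+\frac{d-4}{2}\log t+C_\ell\Big).
$$
The lags found in \cite{Ga} and \cite{Ma} are therefore the two extreme ones. Our last result contains the conjecture \eqref{eq:conj}.

\begin{cor}\label{cor:HR}
Let $d\ge2$ and let $u_0$ be the indicator function of $\{x_d\le\gamma(x')\}$, where $\gamma$ is measurable and locally bounded on $\R^{d-1}$. Let $X_\ell(t,x')=\sup\{x_d:u(t,x',x_d)\ge\ell\}$. The following holds as $t\to\infty$, locally uniformly in $x'$.
\begin{enumerate}
\item If $\gamma(x')=\kappa\log(1+|x'|)+O(1)$, then
$$
2t-X_\ell(t,x')=O(1)+\begin{cases}\frac{3-\kappa}{2}\log t&\text{if }\kappa>1-d,\\[1mm]
\frac{d+2}{2}\log t-\log\log t&\text{if }\kappa=1-d,\\[1mm]
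\frac{d+2}{2}\log t&\text{if }\kappa<1-d.\end{cases}
$$
\item If $\gamma(x')/\log|x'|\to\kappa\ge1-d$ as $|x'|\to\infty$, then
$$
2t-X_\ell(t,x')=\frac{3-\kappa}{2}\log t+o(\log t).
$$
\end{enumerate}
\end{cor}

\begin{proof}
For (1), by comparison and translation in $x_d$, we may assume that $\gamma=\kappa\log(1+|x'|)$. This function is Lipschitz, so \eqref{eq:thick} holds. Let $x_d=2t+s$ with $|s|\le C\log t$. For $|y'|\le3t$,
$$
e^t\int_{-\infty}^{\gamma(y')}(4\pi t)^{-1/2}e^{-(x_d-y_d)^2/4t}\dd y_d\asymp t^{-1/2}e^{\gamma(y')-s},
$$
and the region $|y'|>3t$ contributes $O(e^{-t})$ to $V$. Hence
$$
V(t,x',2t+s)\asymp t^{-d/2}e^{-s}\int_{\R^{d-1}}(1+|y'|)^\kappa e^{-|x'-y'|^2/4t}\dd y' .
$$
In the three cases, the last integral is of order $t^{(\kappa+d-1)/2}$, $\log t$ and $1$ respectively. Since $V$ is decreasing in $x_d$, \eqref{eq:sets} gives (1).

For (2), given $\varepsilon>0$, the function $\gamma$ lies between the two functions $(\kappa\pm\varepsilon)\log(1+|x'|)\pm C_\varepsilon$. We apply (1) to both and let $\varepsilon$ tend to zero.
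\end{proof}

\end{document}
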